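\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thr}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{obs}[thr]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\newtheorem{quest}[thr]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\pc{\operatorname{pc}}
\def\xc{\operatorname{xc}}
\def\rk{\operatorname{rank}_+}
\def\vol{\operatorname{vol}}
\def\cone{\operatorname{cone}}
\def\eps{\varepsilon}

\begin{document}

\title{Asymptotically optimal extensions of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest extension complexity of a convex $n$-gon is equal to $(2\sqrt2+o(1))\sqrt n$.
\end{abstract}

\maketitle

This paper gives an asymptotically exact answer to the following question.

\begin{quest}\label{quest}
Let $\pc(n)$ be the least integer such that each convex $n$-gon is a linear image of a polytope with no more than $\pc(n)$ facets. How fast does $\pc(n)$ grow?
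\end{quest}

A count of parameters shows that about $\sqrt{8n}$ facets can be necessary, and we prove that about this many always suffice. We argue with matrices, so we start by translating the question into their language.

\section{Introduction}

The \textit{extension complexity} $\xc(P)$ of a polytope $P$ is the least number of facets in a polytope that projects linearly onto $P$. It measures the size of the smallest linear program that describes $P$ with the help of additional variables. A \textit{slack matrix} of $P$ has a row for each facet and a column for each vertex, and its entries are the slacks of the facet inequalities at the vertices. The \textit{nonnegative rank} $\rk M$ of a nonnegative matrix $M$ is the least number of nonnegative rank-one matrices that add up to $M$.

\begin{thr}[Yannakakis~\cite{Yan}]\label{thrYan}
If $S$ is a slack matrix of a polytope $P$ of positive dimension, then $\xc(P)=\rk S$.
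\end{thr}

\begin{cor}[{\cite[Corollary 3]{Shi}, see also \cite[Lemma 2.4]{KSZ}}]\label{cormat}
For $n\geqslant3$, the maximum of $\rk M$ over the nonnegative matrices $M$ of rank at most three with at most $n$ rows is $\pc(n)$.
\end{cor}

We use this description to define $\pc(x)$ for every real $x\geqslant0$. The resulting function is nondecreasing and satisfies $\pc(x)\leqslant x$. By transposition, it also bounds the nonnegative rank of such matrices with at most $x$ columns.

\section{Earlier bounds and the main result}

Beasley and Laffey~\cite{BL} conjectured, in the language of matrices, that $\pc(n)=n$. Fiorini, Rothvo\ss{} and Tiwary~\cite{FRT} proved that $\pc(n)\geqslant\sqrt{2n}$ by counting parameters, and Padrol refined their count.

\begin{thr}[{Padrol~\cite[Corollary 20]{Pad}}]\label{thrPad}
All convex $n$-gons outside a set of Lebesgue measure zero have extension complexity at least $2\sqrt{2n-2}-1$.
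\end{thr}

The first nontrivial upper bound, $\lceil6n/7\rceil$, was found by Shitov~\cite{Shi7} and by Padrol and Pfeifle~\cite{PP}. The best published bound that we know is the following one.

\begin{thr}[Shitov~\cite{Shi}]\label{thrShi}
The inequality $\pc(n)\leqslant147\,n^{2/3}$ holds for $n\geqslant3$.
\end{thr}

Kwan, Sauermann and Zhao~\cite{KSZ} obtained the bound $24\sqrt n$ for polygons inscribed in a circle. They also showed that the extension complexity of a random polygon has the order $\sqrt n$ in two standard models, and they asked if $O(\sqrt n)$ holds in general. Shitov~\cite{Shi} conjectured, on the contrary, that $\pc(n)/\sqrt n$ is unbounded. Recently, Black, Hertrich, Kober and Loho~\cite{BHKL} proved an $O(\sqrt n)$ bound for the \textit{virtual} extension complexity of polygons, a quantity that may be smaller than $\xc$. We show that Theorem~\ref{thrPad} gives both the right order and the right constant.

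\begin{thr}\label{thrmain}
We have $\pc(n)=2\sqrt{2n}+O\left(\sqrt n\,(\log n)^{-1/8}\right)$.
\end{thr}

The next statement follows at once from Corollary~\ref{cormat} and Theorems~\ref{thrPad} and~\ref{thrmain}.

\begin{cor}
Almost every convex $n$-gon has extension complexity $(2\sqrt2+o(1))\sqrt n$. The largest nonnegative rank of a nonnegative rank-three matrix with $n$ rows has the same asymptotics.
\end{cor}

\section{Preliminaries}

We use two standard properties of the nonnegative rank without comment. It is subadditive when a matrix is written as a sum of nonnegative matrices or cut into blocks. It does not grow when the rows, or the columns, are replaced by their nonnegative combinations.

We write $[r]=\{1,\ldots,r\}$, and $\mathbf 1[E]$ is the indicator of a statement $E$. The iterated logarithm $\log^*$ is taken to be at least one. To \textit{rescale} a collection of vectors is to multiply each of them by its own positive number.

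Besides Theorem~\ref{thrShi} and Brouwer's fixed point theorem, the proof relies on three known results. The first is the Erd\H os--Szekeres theorem~\cite{ES}, by which any $d^2$ real numbers in a row contain a weakly monotone subsequence of length $d$. The other two are as follows.

\begin{thr}[Szemer\'edi~\cite{Sze}]\label{thrDS}
Fix an integer $a$. If a sequence over $H$ symbols has no two equal adjacent terms and no alternating subsequence $X,Y,X,Y,\ldots$ of length $a$ with $X\neq Y$, then its length is $O(H\log^*H)$.
\end{thr}

\begin{thr}[{Chan and Har-Peled~\cite[Lemma 3.12]{CH}}]\label{thrCH}
Consider at most $N$ points and at most $N$ half-spaces in $\R^3$. If no $W$ of the half-spaces contain $W$ common points of the collection, then the number of incidences is $O(WN)$.
\end{thr}

Here is the plan. We cut the boundary of a polygon into short arcs, and in Section~\ref{secarcs} we describe each arc by three vectors and three functionals. Sections~\ref{secscale} and~\ref{secconf} rescale these so that the slacks inside a typical arc are at most one, while its slacks with all but a few other arcs are large. Section~\ref{seclabel} distributes the arcs among about $\sqrt{n/2}$ families. The main part of our factorization, given in Section~\ref{seccompl}, has two terms for each family and about $\sqrt{2n}$ terms shared by all families. It is exact inside every arc, and it is switched off on those pairs of arcs where it might exceed the slack. The remainder reduces to matrices indexed by the arcs, which are shown in Section~\ref{secconst} to be negligible.

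The count of two terms per family plus the shared terms is modeled on Shitov's construction for glueing three-dimensional extensions~\cite{Shi}. The technique of subtracting shared rank-one terms from a rescaled slack matrix is due to Kwan, Sauermann and Zhao~\cite{KSZ}, and Section~\ref{secconst} follows it closely.

\section{Arcs and their frames}\label{secarcs}

We call a sequence of $N\geqslant3$ vectors in a three-dimensional space \textit{convex} if it can be rescaled to the list of vertices, in cyclic order, of a convex polygon lying in a plane that misses the origin. Any three of its terms are linearly independent, and the terms on which a given linear functional is positive form a cyclic interval.

\begin{obs}\label{obsconv}
Let $u_1,\ldots,u_N\in\R^3$ and linear functionals $\lambda_1,\ldots,\lambda_N$ satisfy $\lambda_b(u_c)\geqslant0$, with equality exactly when $c\in\{b,b+1\}$ modulo $N\geqslant 3$. Then both sequences are convex.
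\end{obs}

\begin{proof}
Rescale the vectors into the plane $\sum\lambda_b=1$. Any two consecutive points are distinct and lie on a supporting line that contains no other point of the list. The argument for the functionals is symmetric.
\end{proof}

From now on, $P$ is a convex polygon in a plane of $\R^3$ that misses the origin. We identify each edge with a linear functional $f$ that vanishes on it and is positive at the other vertices. Thus the slack matrix has the entries $f(v)$. For every vertex $p$, we fix a functional $\ell_p$ that vanishes at $p$ and is positive at the other vertices.

An \textit{arc} is a counterclockwise boundary path that has at least two edges and misses at least one vertex. A \textit{subdivision} is a partition of the edges into $N\geqslant3$ arcs, numbered in cyclic order.

\begin{defn}
Let $b$ be an arc from $p$ to $p'$. Let $h_b$ be a functional that vanishes at $p,p'$ and is negative at the inner vertices of $b$. The functionals $\ell_p,\ell_{p'},h_b$ are linearly independent, so there is a vector $o_b$ with $\ell_p(o_b)=\ell_{p'}(o_b)=0$ and $h_b(o_b)<0$. The \textit{frame} of $b$ consists of the two bases
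$$(e_{b1},e_{b2},e_{b3})=(p,o_b,p'),\qquad(\varphi_{b1},\varphi_{b2},\varphi_{b3})=(\ell_{p'},h_b,\ell_p).$$
\end{defn}

Note that $\varphi_{bs}(e_{bt})=0$ for $s\neq t$, and $\varphi_{bs}(e_{bs})$ has the sign $\sigma_s$, where
$$(\sigma_1,\sigma_2,\sigma_3)=(1,-1,1).$$
We write $\cone(e_b)$ and $\cone(\varphi_b)$ for the cones generated by the two bases. A vector lies in $\cone(e_b)$ if and only if $\ell_p$, $\ell_{p'}$ and $-h_b$ are nonnegative on it. A functional lies in $\cone(\varphi_b)$ if and only if it is nonnegative at $p$, $p'$ and $-o_b$.

\begin{obs}\label{obssign}
Let a functional $\lambda$ be nonnegative at the endpoints of an arc $b$. If $\lambda$ vanishes at an inner vertex of $b$, then $\lambda(o_b)\leqslant0$. If $\lambda$ vanishes at a vertex outside $b$, then $\lambda(o_b)\geqslant0$, and this is strict if $\lambda$ is positive at the endpoints.
\end{obs}

\begin{proof}
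A vertex other than $p,p'$ has the form $w_1p+w_2o_b+w_3p'$ with $w_1,w_3>0$. We have $w_2>0$ for the inner vertices of $b$, and $w_2<0$ for those outside $b$.
\end{proof}

\begin{lem}\label{lemframe}
The arcs of any subdivision have the following properties.

(i) The vertices of $b$ lie in $\cone(e_b)$, and its edges lie in $\cone(\varphi_b)$.

(ii) If $b\neq c$, then $\varphi_{bs}(e_{ct})\geqslant0$ for all $s,t$.

(iii) For every $s$, the sequences $(e_{bs})_b$ and $(\varphi_{bs})_b$ are convex.

(iv) If an arc $B$ contains $b$, then $e_{bs}\in\cone(e_B)$ and $\varphi_{bs}\in\cone(\varphi_B)$ for all $s$.
\end{lem}

\begin{proof}
In (i), the claim on the vertices is clear. Every edge of $b$ vanishes at an inner vertex of $b$, so the claim on the edges follows from Observation~\ref{obssign}.

In (ii), the functional $\varphi_{bs}$ is nonnegative at the endpoints of $c$. Either it equals $\ell_p$ for an endpoint $p$ of $c$, and then it vanishes at $o_c$, or it vanishes at a vertex outside $c$, and then Observation~\ref{obssign} applies.

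Let $p_b$ be the first vertex of $b$. The nonnegative number $h_b(p_c)$ is zero exactly when $c\in\{b,b+1\}$. By Observation~\ref{obssign}, the nonnegative number $\ell_{p_b}(o_c)$ is zero exactly when $c\in\{b-1,b\}$. So (iii) follows from Observation~\ref{obsconv}.

In (iv), we may assume $B\neq b$. Then some endpoint of $B$ is outside $b$, and Observation~\ref{obssign} applied to $-h_B$ gives $h_B(o_b)\leqslant0$. Also, $\ell_p(o_b)\geqslant0$ for both endpoints $p$ of $B$, so $o_b\in\cone(e_B)$. The vectors $e_{b1},e_{b3}$ are covered by (i). Finally, each $\varphi_{bs}$ is nonnegative at the endpoints of $B$, and it either belongs to the frame of $B$ or vanishes at an inner vertex of $B$. Hence $\varphi_{bs}(o_B)\leqslant0$.
\end{proof}

The next inequality will allow us to scale the vectors and the functionals independently of each other.

\begin{lem}\label{lemdet}
Let $b_1,b_2,b_3$ be distinct arcs of a subdivision, fix $s$, and put $a_{ij}=\varphi_{b_is}(e_{b_js})$. Then $|a_{11}a_{22}a_{33}|\leqslant|\det(a_{ij})|$.
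\end{lem}

\begin{proof}
\textit{Case 1.} Let $s=2$, so $a_{ii}<0$ and $a_{ij}\geqslant0$ for $i\neq j$. The vector $w=a_{ij}o_{b_i}+|a_{ii}|o_{b_j}$ satisfies $h_{b_i}(w)=0$, and the other two functionals of the frame of $b_i$ are nonnegative on it. So $w$ is a nonnegative combination of the endpoints of $b_i$. Therefore $h_{b_j}(w)\geqslant0$, which means that $a_{ij}a_{ji}\geqslant a_{ii}a_{jj}$. Now we expand the determinant. The identity permutation contributes $-|a_{11}a_{22}a_{33}|$, each of the three transpositions contributes at least $|a_{11}a_{22}a_{33}|$, and the two remaining terms are nonnegative.

\textit{Case 2.} Let $s=3$. We may assume that $b_1,b_2,b_3$ are in cyclic order, and we denote their first vertices by $q_1,q_2,q_3$ and their last vertices by $u_1,u_2,u_3$. The arcs from $q_i$ to $q_{i+1}$, with indexes modulo three, form a subdivision. If $(q_i,o_i,q_{i+1})$ are the vectors of their frames, then $u_i\in\cone(q_i,o_i,q_{i+1})$ by Lemma~\ref{lemframe}(i).

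We take $\ell_{q_1},\ell_{q_2},\ell_{q_3}$ as coordinates. Then $o_1,o_2,o_3$ are positive multiples of $(0,0,1)$, $(1,0,0)$, $(0,1,0)$, and the $i$th coordinate of $q_i$ is zero while the other two are positive. So $q_1,o_1,q_2,o_2,q_3,o_3$ lie in this cyclic order on the boundary of the nonnegative octant. We need to check that
$$\det(u_1,u_2,u_3)\geqslant\ell_{q_1}(u_1)\,\ell_{q_2}(u_2)\,\ell_{q_3}(u_3).$$
Both sides are trilinear, so we may assume $u_i\in\{q_i,o_i,q_{i+1}\}$. If $u_i\neq q_{i+1}$ for some $i$, then the right-hand side is zero, and the left-hand side is nonnegative because of the cyclic order. Otherwise, the matrix with columns $q_2,q_3,q_1$ has zeros at the positions $(2,1)$, $(3,2)$, $(1,3)$, so its determinant is the product of the diagonal entries plus one more positive term.

The case $s=1$ is the mirror image of Case 2.
\end{proof}

\section{Scaling a convex sequence}\label{secscale}

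For a finite set of at least three vectors, we define its \textit{volume} as the largest absolute value of the determinant of three of them. By Cramer's rule, if a triple attaining a positive volume is taken as a basis, then all vectors of the set have their coordinates in $[-1,1]$.

We want a scaling in which short runs of consecutive vectors have bounded volume, while no large set has small volume. The fixed point argument below is in the spirit of fractional stable matchings in hypergraphs~\cite{AF}.

\begin{lem}\label{lemscale}
Let $u_1,\ldots,u_N$ be a convex sequence, let $0<\eps<1/2$, and assume that $q=\lceil\eps^{-2}\log^*N\rceil$ does not exceed $\eps N$. Then the sequence can be rescaled so that

(a) for some set $Z$ of at most $2\eps N$ indexes, any $q+1$ vectors with indexes outside $Z$ have volume greater than one;

(b) the set $[N]$ splits into $O(\eps N)$ intervals such that any three vectors from the same interval have volume at most $12$.
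\end{lem}

\begin{proof}
We may assume that all triples have their volumes in $[\delta,1]$, where $\delta>0$. For $x\in[1,2/\delta]^N$ and a $q$-element set $X\subset[N]$, let $\vol_x(X)$ be the volume of $\{x_iu_i:i\in X\}$, and put
$$\psi_X(x)=\max\{0,\min\{1,2-\vol_x(X)\}\},\qquad d_i(x)=\sum_{X\ni i}\psi_X(x).$$
Consider the continuous map that replaces every $x_i$ by the point of $[1,2/\delta]$ nearest to $x_i+d_i(x)-1$. By Brouwer's theorem, it has a fixed point $x$, which we keep for the rest of the proof. We write $w_i=x_iu_i$.

If $x_i=2/\delta$, then $d_i=0$, and $x$ is not fixed. Hence $d_i\leqslant1$ for all $i$, and $d_i<1$ is possible only if $x_i=1$. Fewer than $q$ indexes have $d_i<1$, because $q$ such indexes would form a set with $\psi_X=1$. Also, any $q+1$ of the vectors $w_i$ have volume greater than one, since otherwise each of them would have $d_i\geqslant q$.

Next we cover most of the indexes by few sets with $\psi_X>0$. Let $U$ be the set of those indexes with $d_i=1$ that are not yet covered. We have
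$$\sum_X\psi_X\,|X\cap U|=|U|,\qquad\sum_X\psi_X\leqslant N/q.$$
So, as long as $|U|>\eps N$, we can choose a set $X$ with $\psi_X>0$ and $|X\cap U|>\eps q$. This process stops after $H$ steps, where $1\leqslant H\leqslant N/(\eps q)$. The set $Z$ of uncovered indexes has at most $\eps N+q\leqslant2\eps N$ elements.

For every chosen $X$, take a triple attaining $\vol_x(X)<2$ as a basis, and let $\|\cdot\|_X$ be the maximum norm in this basis. Then $\|w_i\|_X\leqslant1$ for $i\in X$, and any three vectors of norm at most one have volume at most $3!\cdot2=12$. Our final vectors are
$$w_i\big/\min\nolimits_X\|w_i\|_X,$$
where the minimum is over the chosen sets. For $i\notin Z$, the denominator is at most one, which proves (a).

Label $i$ by the earliest chosen set that attains the minimum. Three final vectors with the same label have volume at most $12$, so it remains to count the runs of equal labels. Each norm is a maximum of six linear functionals. Hence the truth of $\|w_i\|_X>\|w_i\|_Y$ is determined by $36$ strict linear inequalities on $w_i$. By convexity, each of them changes its truth value at most twice as $i$ runs from $1$ to $N$. If $X$ was chosen before $Y$, then $\|w_i\|_X>\|w_i\|_Y$ is false at the indexes labeled $X$ and true at those labeled $Y$. So the labels contain no alternating subsequence of length $74$. By Theorem~\ref{thrDS}, the number of runs is $O(H\log^*H)=O(\eps N)$.
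\end{proof}

\section{Frames with few conflicts}\label{secconf}

We now allow the six members of every frame to be rescaled, independently for different arcs. This does not affect Lemmas~\ref{lemframe} and~\ref{lemdet}.

\begin{defn}
The frame of $b$ is \textit{normal} if $\varphi_{bs}(e_{bs})=\sigma_s$ for $s=1,2,3$. Distinct arcs $b,c$ are in $\Lambda$\textit{-conflict} if $\varphi_{bs}(e_{ct})<\Lambda$ or $\varphi_{cs}(e_{bt})<\Lambda$ for some $s,t$.
\end{defn}

\begin{thr}\label{thrconf}
For every $\Lambda\geqslant1$, there is a constant $K_\Lambda$ with the following property. Given $0<\eps<1/2$ and a subdivision of any convex polygon into $N$ arcs, we can delete at most $\eps N$ arcs and rescale the frames so that each remaining arc has a normal frame and is in $\Lambda$-conflict with at most $K_\Lambda\,\eps^{-3}\log^*N$ remaining arcs.
\end{thr}

\begin{proof}
In this proof, the implied constants depend on $\Lambda$ only. It is enough to delete $O(\eps N)$ arcs, because $\eps$ can be divided by a constant. Let $q=\lceil\eps^{-2}\log^*N\rceil$. If $q>\eps N$, then $N<2\eps^{-3}\log^*N$, and any normal frames will do.

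Otherwise, we apply Lemma~\ref{lemscale} to each of the six sequences in Lemma~\ref{lemframe}(iii), and we delete the arcs of the six sets $Z$. The determinants of functionals are computed in the dual of the standard basis, so a $3\times3$ determinant $\det(\varphi_i(e_j))$ is the product of the determinants of the functionals and of the vectors.

The six partitions in Lemma~\ref{lemscale}(b) have a common refinement with $O(\eps N)$ intervals. By Lemma~\ref{lemdet}, for three arcs $b$ in the same interval and any fixed $s$, the product of the three numbers $|\varphi_{bs}(e_{bs})|$ is at most $144<6^3$. So we can delete at most six arcs from every interval to get
\begin{equation}\label{eqdiag}
0<|\varphi_{bs}(e_{bs})|\leqslant6
\end{equation}
for all remaining $b$ and all $s$.

Now fix $s,t$, and consider the points $e_{ct}$ and the half-spaces $\{y:\varphi_{bs}(y)\leqslant6\Lambda\}$ over the remaining arcs. Suppose that $2W\geqslant6$ of these half-spaces contain $2W$ common points. Then there are disjoint sets $F,V$ of $W$ arcs each such that $0\leqslant\varphi_{bs}(e_{ct})\leqslant6\Lambda$ for $b\in F$ and $c\in V$. All $3\times3$ minors of this matrix are at most $R^2:=6(6\Lambda)^3$ in absolute value. Hence one of the sets $\{\varphi_{bs}:b\in F\}$ and $\{e_{ct}:c\in V\}$ has volume at most $R$.

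In the basis given by a triple attaining its volume, this set lies in $[-1,1]^3$. Cut the cube into $O(1)$ cubes of side at most $\eta=(6R)^{-1/2}$. Three vectors $u,u',u''$ in the same small cube have volume
$$|\det(u,u'-u,u''-u)|\leqslant6\eta^2R=1.$$
By Lemma~\ref{lemscale}(a), a small cube contains at most $q$ vectors of the set, so $W=O(q)$.

Theorem~\ref{thrCH} now shows that there are $O(qN)$ incidences for each of the nine pairs $s,t$. We delete the $O(\eps N)$ arcs that take part in more than $q/\eps$ incidences in total. Finally, we make the frames normal by dividing each $\varphi_{bs}$ by $|\varphi_{bs}(e_{bs})|$. In view of~\eqref{eqdiag}, every $\Lambda$-conflict comes from an incidence.
\end{proof}

\section{Subtracting a constant}\label{secconst}

The remainder in our factorization will consist of rank-three matrices from which a constant is subtracted. Such matrices can have rank four, so Theorem~\ref{thrShi} does not apply to them directly. We begin with a case that reduces to rank three.

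\begin{lem}\label{lemstair}
Let $M$ be a matrix with at most $w$ rows and with the entries $\langle x_b,y_c\rangle-z_c$, where $x_b,y_c\in\R^3$ are nonnegative vectors and $z_c\in\R$. If $\langle x_b,y_c\rangle\geqslant3z_c$ for all $b,c$, then $\rk M=O(w^{14/15})$.
\end{lem}

\begin{proof}
Put $d=\lfloor w^{1/5}\rfloor$. Given any $d^4$ rows, sort them by the first coordinate of $x_b$ and apply the Erd\H os--Szekeres theorem twice. We get a \textit{chain} of $d$ rows along which all three coordinates are weakly monotone. So the rows split into at most $w/d$ chains and fewer than $d^4$ further rows.

Fix a chain and a column $c$. The three sets $\{b:x_{bi}y_{ci}\geqslant z_c\}$ cover the chain, and each of them is an initial or a final segment. Hence two of them cover the chain, say those with the indexes $i$ and $j$. Sort the columns into three classes according to $\{i,j\}$. On each class, the rows of the chain are the sum of the nonnegative matrix $(x_{bi}y_{ci}+x_{bj}y_{cj}-z_c)$, which has rank at most three, and a nonnegative matrix of rank at most one. By Corollary~\ref{cormat} and Theorem~\ref{thrShi},
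$$\rk M\leqslant(w/d)\cdot3\,(147\,d^{2/3}+1)+d^4=O(w^{14/15}).\qedhere$$
\end{proof}

\begin{thr}\label{thrconst}
Consider a subdivision into $N$ arcs with arbitrarily rescaled frames. Fix $s,t$, a real number $\gamma$, and two sets $F,V$ of arcs. Assume that the numbers $A(b,c)=\varphi_{bs}(e_{ct})$, where $b\in F$ and $c\in V$, satisfy
$$A(b,c)=\gamma\ \text{ if }b=c,\qquad A(b,c)\geqslant12|\gamma|\ \text{ if }b\neq c.$$
Then the nonnegative matrix $M=(A(b,c)-\gamma)$ satisfies $\rk M=O(N^{29/30})$, and the implied constant is absolute.
\end{thr}

\begin{proof}
We may assume that $N$ is large. Merge the arcs into $\lfloor\sqrt N\rfloor$ \textit{long} arcs, each made of at most $w=O(\sqrt N)$ consecutive ones. Apply Theorem~\ref{thrconf} to the long arcs with $\Lambda=12$ and $\eps=N^{-1/30}$. The deleted long arcs contain $O(N^{29/30})$ rows and columns of $M$, which we remove at the cost of one term each. The remaining long arcs can be colored with $O(N^{1/10}\log^*N)$ colors so that no two of the same color are in $12$-conflict.

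Number the columns within each long arc by $1,2,\ldots$, and let the \textit{tag} of a column be the pair of its color and its number. There are $O(N^{3/5}\log^*N)$ tags. By Lemma~\ref{lemframe}(iv), the vector $e_{ct}$ has nonnegative coordinates in the frame of the long arc containing $c$. We denote their sum by $\kappa(c)>0$. Similarly, for a row $b$ in a long arc $B$, we write $\varphi_{bs}=\sum_ix_{bi}\varphi_{Bi}$ with $x_{bi}\geqslant0$.

If this $B$ contains a column $u$ with the same tag as $c$, we put
$$\theta=\kappa(c)/\kappa(u),\qquad E(b,c)=\theta M(b,u).$$
Otherwise, we put $\theta=0$ and $E(b,c)=0$. On the columns with a given tag, $E$ is nonnegative and has rank at most one. Therefore $\rk E=O(N^{3/5}\log^*N)$.

Fix $B$ and consider the rows of $M-E$ that lie in $B$. They vanish on the columns in $B$, since $u=c$ there. For a column $c$ outside $B$, we have
$$(M-E)(b,c)=\langle x_b,y_c\rangle-z_c,\qquad y_{ci}=\varphi_{Bi}(e_{ct})-\theta\varphi_{Bi}(e_{ut}),\qquad z_c=\gamma(1-\theta),$$
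where the term with $u$ is omitted if $\theta=0$. We check the assumptions of Lemma~\ref{lemstair}.

If $\theta=0$, then $y_c$ is nonnegative by Lemma~\ref{lemframe}(ii) and (iv), and $\langle x_b,y_c\rangle=A(b,c)\geqslant12|z_c|$. If $\theta>0$, then the long arc of $c$ has the color of $B$, so
$$\varphi_{Bi}(e_{ct})\geqslant12\,\kappa(c),\qquad\theta\,|\varphi_{Bi}(e_{ut})|\leqslant\theta\kappa(u)=\kappa(c).$$
It follows that $y_c$ is nonnegative and $\langle x_b,y_c\rangle\geqslant\frac{11}{12}A(b,c)$. Since $|\gamma|\leqslant|A(b,u)|$, the same inequalities give
$$\theta|\gamma|\leqslant\theta|A(b,u)|\leqslant\kappa(c)\sum\nolimits_ix_{bi}\leqslant A(b,c)/12.$$
Thus $|z_c|\leqslant\max\{|\gamma|,\theta|\gamma|\}\leqslant A(b,c)/12$, and so $\langle x_b,y_c\rangle\geqslant3z_c$. Applying Lemma~\ref{lemstair} to every $B$, we get $\rk(M-E)=O(\sqrt N\,w^{14/15})=O(N^{29/30})$.
\end{proof}

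\section{Labeling the arcs}\label{seclabel}

Treating the color classes of the conflict graph separately, as we just did, loses a factor equal to the number of colors. The next lemma lets us avoid this loss in the main term. Its indexing by subsets resembles the coded caching scheme of Maddah-Ali and Niesen~\cite{MN}.

\begin{lem}\label{lemlabel}
Let $\Gamma$ be a graph with at most $N$ vertices and maximum degree at most $C$, and let $r>C$ be an integer. Put
$$L=\binom rC,\qquad\mu=\frac N{L(r-C)}.$$
After deleting at most $\left(C/r+(C+1)/\sqrt\mu\right)N$ vertices, we can give the remaining vertices $b$ distinct labels $(J_b,\tau_b,a_b)$ so that

(i) $J_b$ is a $C$-element subset of $[r]$, $\tau_b\in[r]\setminus J_b$, and $a_b\in[\lceil\mu\rceil]$;

(ii) $\tau_b\in J_c$ whenever $b$ and $c$ are adjacent.
\end{lem}

\begin{proof}
Choose all $\tau_b\in[r]$ independently and uniformly. Delete $c$ if $\tau_c=\tau_b$ for a neighbor $b$, which has probability at most $C/r$. For every other $c$, choose $J_c$ independently and uniformly among the $C$-element subsets of $[r]\setminus\{\tau_c\}$ that contain $\tau_b$ for all neighbors $b$ of $c$.

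For $\tau\notin J$, let $X_{J\tau}$ count the surviving vertices $c$ with $(J_c,\tau_c)=(J,\tau)$. The construction is invariant under the permutations of $[r]$, so these $N/\mu$ random variables have the same mean, which is at most $\mu$. The outcomes at two vertices at distance greater than two are independent, so the variance of $X_{J\tau}$ is at most $(C^2+1)\mu$. Hence the expectation of $\max\{0,X_{J\tau}-\mu\}$ is at most $(C+1)\sqrt\mu$.

For every pair $(J,\tau)$, delete the vertices in excess of $\lceil\mu\rceil$ and give distinct numbers $a_b$ to the rest. The expected number of all deletions is within the stated bound.
\end{proof}

\section{Completing the proof}\label{seccompl}

We are now able to factorize all but a small part of the slack matrix with the optimal number of terms.

\begin{thr}\label{thrrec}
For large $n$ and $\eps=(\log n)^{-1/4}$, we have
$$\pc(n)\leqslant(1+O(\eps))\cdot2\sqrt{2n}+2\pc(4\eps n).$$
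\end{thr}

\begin{proof}
\textit{Step 1. The arcs.} We take $\Lambda=12\cdot202$ and
$$C=\lceil K_\Lambda\,\eps^{-3}\log^*n\rceil,\quad r=\lceil C/\eps\rceil,\quad L=\binom rC,\quad k=\left\lceil\frac{\sqrt{2n}}L\right\rceil,\quad N=\left\lceil\frac nk\right\rceil.$$
Since $\log L\leqslant C\log(2e/\eps)=o(\log n)$, the numbers $C,r,L$ are $n^{o(1)}$. The numbers $k$, $N$ and $\mu=N/(L(r-C))$ are $n^{1/2+o(1)}$.

Subdivide a given convex $n$-gon into $N$ arcs with at most $k$ edges each, and assign every vertex to the arc of the edge that starts at it. Apply Theorem~\ref{thrconf}, and then apply Lemma~\ref{lemlabel} to the graph of $\Lambda$-conflicts between the remaining arcs. At most $3\eps N$ arcs are deleted in total. They account for at most $4\eps n$ rows and at most $4\eps n$ columns of the slack matrix, which cost at most $2\pc(4\eps n)$ terms by Corollary~\ref{cormat}. Let $S$ be the rest of the slack matrix. From now on, $f$ is an edge of a retained arc $b$, and $v$ is a vertex assigned to a retained arc $c$.

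By Lemma~\ref{lemframe}(i), we can rescale the rows and columns of $S$ so that
$$f=\sum\nolimits_sf_s\varphi_{bs},\qquad v=\sum\nolimits_tv_te_{ct},$$
where $(f_1,f_2,f_3)$ and $(v_1,v_2,v_3)$ are probability vectors. For any probability vector $u$, put
$$T(f,u)=f_1u_1-f_2u_2+f_3u_3\geqslant-1.$$
We write $T(f,v)$ when $u=(v_1,v_2,v_3)$. The frames are normal, so $T(f,v)=S(f,v)$ if $b=c$. Since the coordinates of both $u$ and $v$ add up to one, we always have
\begin{equation}\label{eqtwo}
T(f,v)=T(f,u)+(f_1+f_2)(v_1-u_1)+(f_2+f_3)(v_3-u_3).
\end{equation}

\textit{Step 2. The main terms.} A \textit{family} is a pair $i=(\tau,a)\in[r]\times[\lceil\mu\rceil]$, and the family of an arc $b$ is $i_b=(\tau_b,a_b)$. The number of families is
$$m=r\lceil\mu\rceil\leqslant\frac N{(1-\eps)L}+r\leqslant(1+O(\eps))\sqrt{n/2}.$$
Give the families distinct words of length $100$ over an alphabet of $\beta=\lceil m^{1/100}\rceil$ letters, and let $\Delta(i,i')$ be the Hamming distance between the words of $i$ and $i'$.

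A \textit{slot} is a pair $j=(J,\nu)$, where $J$ is a $C$-element subset of $[r]$ and $\nu\in[k]$. The number of slots is $Lk\leqslant\sqrt{2n}+L$. If $v$ is the $\nu$th vertex assigned to $c$, then its slot is $j(v)=(J_c,\nu)$.

Let $i=(\tau,a)$ be a family and $j=(J,\nu)$ a slot. We define $u^{ij}$ as the coordinate vector of the $\nu$th vertex assigned to the arc labeled $(J,\tau,a)$. If there is no such vertex, we put $u^{ij}=(1,0,0)$. Now let
\begin{align*}
\alpha_j(f)&=\mathbf 1[\tau_b\notin J]\left(T(f,u^{i_bj})+\mathbf 1[J_b\neq J]\right),\\
\rho_{it}(v)&=\mathbf 1[\tau\notin J_c]\left(v_t-u_t^{ij(v)}+\Delta(i,i_c)\right),\qquad t\in\{1,3\}.
\end{align*}
These numbers are nonnegative. For $\alpha_j(f)$, this is clear if $J_b\neq J$. If $J_b=J$, then $u^{i_bj}$ is either $(1,0,0)$ or the coordinate vector of a vertex of $b$ itself, so $T(f,u^{i_bj})\geqslant0$. For $\rho_{it}(v)$, we have $\Delta(i,i_c)\geqslant1$ if $i\neq i_c$, and $u^{ij(v)}=(v_1,v_2,v_3)$ if $i=i_c$. Therefore, the matrix
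$$S'(f,v)=\alpha_{j(v)}(f)+(f_1+f_2)\,\rho_{i_b1}(v)+(f_2+f_3)\,\rho_{i_b3}(v)$$
is a sum of nonnegative matrices of rank at most one, with one for each slot and two for each family. Hence
\begin{equation}\label{eqmain}
\rk S'\leqslant Lk+2m\leqslant(1+O(\eps))\cdot2\sqrt{2n}.
\end{equation}

\textit{Step 3. The remainder.} By~\eqref{eqtwo}, the vectors $u^{ij}$ cancel in $S'$, and we get
$$S'(f,v)=\mathbf 1[\tau_b\notin J_c]\,\big(T(f,v)+\mathbf 1[J_b\neq J_c]+(f_1+2f_2+f_3)\Delta(i_b,i_c)\big).$$
Put $(\omega_1,\omega_2,\omega_3)=(1,2,1)$. For $d\in[100]$, let $\Delta_d(b,c)$ be $100$ if the words of $i_b$ and $i_c$ differ in the $d$th letter, and zero otherwise. Define the matrices
$$D_{std}(b,c)=\varphi_{bs}(e_{ct})-\mathbf 1[\tau_b\notin J_c]\,\big(\sigma_s\mathbf 1[s=t]+\mathbf 1[J_b\neq J_c]+\omega_s\Delta_d(b,c)\big),$$
whose rows and columns are the retained arcs. Using $\sum f_s=\sum v_t=1$, we obtain
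\begin{equation}\label{eqrem}
S(f,v)-S'(f,v)=\frac1{100}\sum_{s,t,d}f_s\,D_{std}(b,c)\,v_t.
\end{equation}

Fix $s,t,d$. Sort the arcs $b$ into at most $Lr\beta$ classes according to $J_b$, $\tau_b$, and the $d$th letter of the word of $i_b$. For classes $F$ and $V$, the block $F\times V$ of $D_{std}$ has the entries $\varphi_{bs}(e_{ct})-\gamma$ with a constant $\gamma$, where $|\gamma|\leqslant202$. We claim that Theorem~\ref{thrconst} applies to every block.

If $\tau_b\in J_c$ on the block, then $\gamma=0$, and $b\neq c$ by Lemma~\ref{lemlabel}(i). So the claim follows from Lemma~\ref{lemframe}(ii). Now let $\tau_b\notin J_c$ on the block. For $b\neq c$, Lemma~\ref{lemlabel}(ii) shows that $b,c$ are not in $\Lambda$-conflict, so $\varphi_{bs}(e_{ct})\geqslant\Lambda\geqslant12|\gamma|$. For $b=c$, we have $\gamma=\sigma_s\mathbf 1[s=t]=\varphi_{bs}(e_{bt})$, as required.

Thus all the matrices $D_{std}$ are nonnegative, and~\eqref{eqrem} gives
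$$\rk(S-S')=O\left((Lr\beta)^2N^{29/30}\right)\leqslant n^{1/100+29/60+o(1)}=O(\eps\sqrt n).$$
Together with~\eqref{eqmain} and Theorem~\ref{thrYan}, this proves the desired bound.
\end{proof}

It remains to deduce Theorem~\ref{thrmain}. By Theorem~\ref{thrrec}, there is $n_0$ such that
$$\pc(n)\leqslant3\sqrt n+2\pc(n/64)\qquad\text{for }n\geqslant n_0.$$
Put $K=\max\{4,\sqrt{n_0}\}$. Since $\pc(x)\leqslant x$ and $3+K/4\leqslant K$, induction gives $\pc(x)\leqslant K\sqrt x$ for all $x\geqslant0$. Substituting this back into Theorem~\ref{thrrec}, we get
$$\pc(n)\leqslant2\sqrt{2n}+O(\sqrt{\eps n})=2\sqrt{2n}+O\left(\sqrt n\,(\log n)^{-1/8}\right).$$
The matching lower bound is Theorem~\ref{thrPad}.\qed

\section{Concluding remarks}

Theorem~\ref{thrmain} answers Question~\ref{quest} up to a factor of $1+o(1)$, and in particular the ratio $\pc(n)/\sqrt n$ converges, against the conjecture in~\cite{Shi}. Although special polygons, such as the regular ones~\cite{BN}, have extensions of logarithmic size, every generic polygon is asymptotically as hard as the worst one.

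We have not determined the lower order terms. Our error term is weak because the number $L$ in Lemma~\ref{lemlabel} is exponential in the degree of the conflict graph, which forces $\eps$ to decay slowly. We do not know if Padrol's bound is sharp up to an additive constant.

\begin{quest}
Is the difference $\pc(n)-2\sqrt{2n}$ bounded?
\end{quest}

\end{document}
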